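# Anomalous critical exponents for the noisy product rule

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Achlioptas processes in which an offered edge is selected with probability proportional to a small negative power of the product, or the sum, of the sizes of the components it joins. We prove that the susceptibility, the critical component sizes and the giant component obey power laws. The exponents satisfy the scaling relations, vary continuously with the strength of the bias, and differ from those of the Erdős–Rényi process. In particular, the giant component has order $\varepsilon^\beta n$ at time $t_c+\varepsilon$, where $0<\beta<1$. The same argument proves convergence to a self-similar profile, with an anomalous exponent, for Smoluchowski's equation with gelling kernels such as $(xy)^{1-\lambda/2}$ for small $\lambda>0$.

## 1 Introduction

We consider random graph processes in which several edges are offered at each step and one of them is added, with a bias towards edges that join small components. The bias is specified by a score and a parameter, as follows.

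**Definition 1.1.** A *score* is a symmetric $C^3$ function $s:(0,\infty)^2\to(0,\infty)$ that is non-decreasing in each variable and homogeneous of degree $1$, such that $s(1,1)=1$ and $x^j\partial_x^js/s$ is bounded for $j=2,3$.

Given a score $s$, a real $\lambda>0$ and an integer $r\ge2$, the *$(s,\lambda)$-process* starts from the empty graph on $n$ vertices. At each step we choose $r$ pairs of vertices, with all $2r$ vertices independent and uniform. Exactly one pair is added as an edge. A pair whose vertices lie in components of sizes $x$ and $y$ is selected with probability proportional to $s(x,y)^{-\lambda}$.

The main examples are the *noisy product rule*, $s=\sqrt{xy}$, and the *noisy sum rule*, $s=(x+y)/2$. Setting $\lambda=0$ gives the Erdős–Rényi process. Letting $\lambda\to\infty$ gives the product and sum rules of explosive percolation [1].

The motivation is the question of universality. Riordan and Warnke [20], using the branching process estimates of Janson, Riordan and Warnke [12], showed that every bounded-size rule has the Erdős–Rényi critical exponents. For unbounded size rules, the transition is continuous [18] and the subcritical evolution has a deterministic limit [19]. For the product rule, it is conjectured in [20] that the giant component grows like $\varepsilon^\beta n$ for some $\beta\in(0,1)$. There is a detailed scaling theory for related rules [7, 11], but it assumes that the exponents exist. We are not aware of any Achlioptas process for which a power law with a non-classical exponent has been proved.

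We prove such power laws for the $(s,\lambda)$-process, for every score and all sufficiently small $\lambda>0$. There is a critical time $t_c$, and there are exponents
$$
a=\tfrac12-\tfrac34\lambda+O(\lambda^2),\qquad \sigma=1-a-\lambda,\qquad \beta=\frac a\sigma=1-\lambda+O(\lambda^2),\qquad \gamma=\frac{1-a}\sigma=1+2\lambda+O(\lambda^2),
\tag{1.1}
$$
with the following properties in the limit $n\to\infty$.

- At time $t_c-\varepsilon$, the susceptibility is asymptotic to a constant times $\varepsilon^{-\gamma}$. The component sizes, in units of $\varepsilon^{-1/\sigma}$, converge to a limiting profile.
- At time $t_c$, the proportion of vertices in components of size at least $k$ is asymptotic to a constant times $k^{-a}$.
- At time $t_c+\varepsilon$, the largest component has $\Theta(\varepsilon^\beta n)$ vertices.

The exponents are independent of $r$ and continuous in $\lambda$. Thus rules with two choices already give a continuum of universality classes.

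The main work is in Section 2, where we prove a self-similarity theorem for a class of coagulation equations (Theorem 2.2). In Section 3 we apply it to Smoluchowski's equation (Theorem 3.1) and to the $(s,\lambda)$-process up to time $t_c$ (Theorem 3.2). In Section 4 we treat the giant component (Theorem 4.1).

The application to Smoluchowski's equation concerns the dynamical scaling hypothesis; see the survey by Aldous [2]. Menon and Pego [16] proved it for the three solvable kernels, and Cañizo and Throm [5] for small bounded perturbations of the constant kernel, which do not gel. For gelling kernels, the classical theory [8] predicts $a=(1-\lambda)/2$ in our notation. Lee's computations [14] indicated that this prediction fails, and Breschi and Fontelos [3] constructed self-similar solutions with anomalous exponents for $(xy)^{1-\lambda/2}$ when $\lambda$ is small. What we add is that the solution started from isolated particles converges to self-similar form. These kernels have also been studied as models of explosive percolation [6, 15].

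The key step is a contraction estimate in a weighted version of Zolotarev's metric [21]. Contraction after rescaling was proved for the solvable kernels by Cañizo, Lods and Throm [4], using Laplace transforms. Weighted $L^1$ norms of primitives were used by Fournier and Laurençot [10] to prove uniqueness. Our norm involves no transform, and this lets it tolerate perturbations such as $(xy)^{-\lambda/2}$, which are not uniformly close to $1$.

**Remark 1.2.** The method is perturbative, and does not reach the product rule itself ($\lambda=\infty$). After $t_c$ we determine the size of the giant component up to constant factors. We do not prove that its rescaled size converges.

### 1.1 Some notation and conventions

Time $t$ means step $\lfloor tn\rfloor$. We write $N_k(tn)$ for the number of vertices in components of size $k$ at time $t$, and $L_1(tn)$ for the size of the largest component. An event holds *whp* if its probability tends to $1$ as $n\to\infty$.

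For a measure $\nu$ on $(0,\infty)$, let $\langle\nu,h\rangle=\int h\,d\nu$ and $m_p(\nu)=\langle \nu,x^p\rangle$. Set
$$
I_h(x,y):=(x+y)h(x+y)-xh(x)-yh(y).
$$
If each vertex in a component of size $k$ has value $h(k)$, then $I_h(x,y)$ is the change in total value when components of sizes $x$ and $y$ merge.

The score $s$ is fixed throughout. In Sections 2.1–2.3, implicit constants depend only on $s$ unless stated otherwise, and $\lambda\le1/60$ is sufficiently small in terms of $s$.

## 2 Self-similarity for a coagulation equation

Given $\Lambda$, let $\mathcal W_\lambda$ be the set of symmetric $C^3$ functions $W:(0,\infty)^2\to(0,\infty)$ such that
$$
-\lambda W\le x\,\partial_xW\le0,\qquad |x^j\partial_x^jW|\le\Lambda\lambda W\quad(j=2,3).
\tag{2.1}
$$
These conditions are preserved by dilations and by positive linear combinations.

Euler's identity gives $0\le x\partial_xs\le s$, so $(x\partial_x)^j\log s$ is bounded for $j=1,2,3$. We may therefore fix $\Lambda=\Lambda(s)$ so that
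$$
(c+s^\lambda)^{-1}\in\mathcal W_\lambda\qquad\text{for all }c\ge0,\ 0<\lambda\le1.
\tag{2.2}
$$

**Definition 2.1.** A *solution with weights in $\mathcal W_\lambda$* is a family of probability distributions $(\rho_k(t))_{k\ge1}$, for $0\le t<t_c\le\infty$, such that $\rho_1(0)=1$ and
$$
\rho_k'=k\sum_{i+j=k}w_t(i,j)\rho_i\rho_j-2k\rho_k\sum_{j\ge1}w_t(k,j)\rho_j .
\tag{2.3}
$$
Here $w_t\in\mathcal W_\lambda$, and $w_t(x,y)$ is continuous in $(t,x,y)$. Let $X_t$ have distribution $\rho(t)$. We require that each moment of $X_t$ is bounded on compact subintervals of $[0,t_c)$, and that $\chi(t):=\mathbb EX_t\to\infty$ as $t\uparrow t_c$.

For $h$ of polynomial growth, (2.3) gives
$$
\frac d{dt}\mathbb Eh(X_t)=\sum_{x,y}w_t(x,y)I_h(x,y)\rho_x\rho_y .
\tag{2.4}
$$
In particular $\mathbb P(X_t\ge k)$ is non-decreasing in $t$, so we may define $\rho_k(t_c)$ as a limit.

We call the weights *asymptotically homogeneous* if there are a constant $C$ and a function $\theta(t)$, tending to a limit in $(0,\infty)$ as $t\uparrow t_c$, such that
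$$
|w_t-\theta(t)s^{-\lambda}|\le Cs^{-2\lambda}\ \text{ on }(0,\infty)^2,\qquad w_t(x,x)\ge x^{-\lambda}\ \text{ for }x\ge1 .
\tag{2.5}
$$
Examples of such solutions are given in Section 3.

**Theorem 2.2 (Self-similarity).** *For every score $s$ there are $\lambda_0>0$ and a continuous function $a=a(\lambda)=\frac12-\frac34\lambda+O(\lambda^2)$ on $(0,\lambda_0]$ with the following property. Let $0<\lambda\le\lambda_0$, and define $\sigma$ and $\beta$ by (1.1). Then every solution with asymptotically homogeneous weights in $\mathcal W_\lambda$ has $t_c<\infty$, and there are constants $B,B_1,B_2,\ldots\in(0,\infty)$ such that the following hold.*

1. *As $\varepsilon\downarrow0$, the measure $\varepsilon^{-\beta}\,\mathbb P(\varepsilon^{1/\sigma}X_{t_c-\varepsilon}\in\cdot\,)$ converges vaguely on $(0,\infty)$ to a non-zero measure. Up to a dilation and a constant factor, the limit depends only on $s$ and $\lambda$.*
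2. *For each integer $p\ge1$ we have $\mathbb EX_{t_c-\varepsilon}^p\sim B_p\,\varepsilon^{-(p-a)/\sigma}$ as $\varepsilon\downarrow0$.*
3. *We have $\sum_k\rho_k(t_c)=1$, and $\sum_{j\ge k}\rho_j(t_c)\sim Bk^{-a}$ as $k\to\infty$.*

The proof occupies the rest of this section. In Section 2.1 we rescale a solution by its own first two moments, which avoids having to guess the exponents. In Section 2.2 we show that the rescaled equation is a contraction on a suitable set of measures. In Section 2.3 we show that solutions stay in this set. In Section 2.4 we compare a solution with its own time shifts.

### 2.1 The rescaled equation

Given a solution, put $\kappa:=\mathbb EX_t^2/\chi$. Define a new time $\tau$ by $\tau(0)=0$ and
$$
\frac{d\tau}{dt}=2\chi\,w_t(\kappa,\kappa).
\tag{2.6}
$$
Let
$$
\nu_\tau:=\frac\kappa\chi\,\mathbb P(X_t/\kappa\in\cdot\,),\qquad W_\tau(x,y):=\frac{w_t(\kappa x,\kappa y)}{w_t(\kappa,\kappa)} .
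$$
We call $(\nu_\tau,W_\tau)$, or any shift of it in $\tau$, a *flow*. Each $\nu_\tau$ is a finite measure supported away from $0$, with all moments finite and $m_1=m_2=1$. Also $W_\tau\in\mathcal W_\lambda$ and $W_\tau(1,1)=1$.

Write
$$
\Gamma_W(\nu,h):=\frac12\iint WI_h\,d\nu\,d\nu,\qquad \xi:=\frac{d\log\chi}{d\tau},\qquad \eta:=\frac{d\log\kappa}{d\tau}.
$$
If $h$ is $C^1$ on $(0,\infty)$ and $h'$ has polynomial growth at infinity, then (2.4) becomes
$$
\frac d{d\tau}\langle\nu,h\rangle=\Gamma_W(\nu,h)+(\eta-\xi)\langle\nu,h\rangle-\eta\langle\nu,xh'\rangle .
\tag{2.7}
$$
Taking $h=x$ and $h=x^2$ gives
$$
\xi=\Gamma_W(\nu,x)=\iint xy\,W\,d\nu\,d\nu,\qquad \xi+\eta=\Gamma_W(\nu,x^2)=\frac32\iint xy(x+y)W\,d\nu\,d\nu .
\tag{2.8}
$$

The case $w_t\equiv1$ gives the *Erdős–Rényi flow* $\nu^0_\tau$. Here $\rho_k=(2tk)^{k-1}e^{-2tk}/k!$, $\chi=(1-2t)^{-1}=e^\tau$ and $\kappa=\chi^2$. Stirling's formula gives $\rho_k=O(k^{-3/2}e^{-k/(2\kappa)})$, so $\sup_\tau m_p(\nu^0_\tau)<\infty$ for every $p>1/2$. It also gives the vague limit
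$$
\nu^0_\tau\to(2\pi)^{-1/2}x^{-3/2}e^{-x/2}\,dx .
\tag{2.9}
$$

Let $A:=1+\sup_\tau(m_{2/3}+m_3)(\nu_\tau^0)$, an absolute constant. Let $\mathcal K$ be the convex set of measures with
$$
m_1=m_2=1,\qquad m_{2/3}+m_3\le A .
$$
Finally, set
$$
b(x):=\max\{1,x^{-1/30}\},\qquad Q(x,y):=(x\wedge y)\bigl((x\vee y)^{2/3}+(x\vee y)^3\bigr).
$$

**Lemma 2.3.** *Suppose that $W\in\mathcal W_\lambda$, $W(1,1)=1$ and $\nu\in\mathcal K$. Then*
$$
1-\lambda(\log_+x+\log_+y)\le W(x,y)\le\min\{b(x)b(y),\ 1+30\lambda\, b(x)b(y)\}.
\tag{2.10}
$$
*For $0.7\le p\le3$ and $x>0$,*
$$
\int y^pb(y)\,\nu(dy)\le A,\qquad\int(x\wedge y)b(x)b(y)\,\nu(dy)\le A .
\tag{2.11}
$$
*Moreover $\iint Q(x,y)b(x)b(y)\,d\nu\,d\nu=O(1)$, and the quantities defined by (2.8) satisfy $\xi=1+O(\lambda)$ and $\eta=2+O(\lambda)$.*

*Proof.* By (2.1), $W$ lies between $((x\vee1)(y\vee1))^{-\lambda}$ and $(b(x)b(y))^{30\lambda}$. This gives (2.10).

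The first bound in (2.11) follows from $y^pb(y)\le y^{2/3}+y^3$. For the second, note that $(x\wedge y)b(x)$ is at most $y^{0.7}$ if $x\le1$, and at most $y$ otherwise.

For $y\le x$ we have $Q\le2(xy)^{5/6}$ if $x\le1$, and $Q\le2x^3y$ otherwise. So (2.11) bounds the double integral. The estimates for $\xi$ and $\eta$ follow from (2.8), (2.10) and (2.11). ∎

### 2.2 A contraction estimate

Define
$$
\omega(z):=M+z^{-7/3},\qquad M:=6(36A)^7 .
$$
Let $\nu$ and $\tilde\nu$ be measures from two flows, and put $\delta=\nu-\tilde\nu$. Set
$$
\Delta(z):=\frac12\int(x-z)_+^2\,\delta(dx),\qquad\|\delta\|:=\int_0^\infty\omega(z)|\Delta(z)|\,dz .
$$
Since $\delta$ annihilates $x$ and $x^2$, we have $\Delta(z)=\langle\delta,1\rangle z^2/2$ for small $z$. Hence the norm is finite.

**Lemma 2.4.** *Suppose that $\varphi(0+)=0$, that $\varphi''$ is locally absolutely continuous, and that $\varphi'''$ is $O(z^{-7/3})$ near $0$ and has polynomial growth at infinity. Then*
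$$
\langle\delta,\varphi\rangle=\int_0^\infty\varphi'''(z)\Delta(z)\,dz .
$$

*Proof.* Apply Taylor's formula at a point $z_0$ below the support of $\delta$. This gives
$$
\langle\delta,\varphi\rangle=\langle\delta,1\rangle\bigl(\varphi(z_0)-z_0\varphi'(z_0)+\tfrac12z_0^2\varphi''(z_0)\bigr)+\int_{z_0}^\infty\varphi'''\Delta\,dz .
$$
The first term tends to $0$ as $z_0\downarrow0$. ∎

We use test functions $h$, with $h''$ locally absolutely continuous, that satisfy
$$
h^{(j)}(x)=O\bigl(x^{3-j}\omega(x)\bigr),\qquad0\le j\le3 .
\tag{2.12}
$$
The functions $x$ and $x^2$ qualify. So does every member of the class $\mathcal H$ defined by
$$
|h'''|\le\omega,\qquad h(0+)=h'(1)=h''(1)=0 .
$$
By Lemma 2.4, $\|\delta\|=\max_{h\in\mathcal H}\langle\delta,h\rangle$, and the maximum is attained when $h'''=\omega\operatorname{sign}\Delta$. In particular, $\|\delta\|=O(1)$ if $\nu,\tilde\nu\in\mathcal K$.

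Write $\bar\nu=(\nu+\tilde\nu)/2$, and define
$$
\mathcal Ah(x):=\int W(x,y)I_h(x,y)\,\bar\nu(dy).
$$
By symmetry, $\Gamma_W(\nu,h)-\Gamma_W(\tilde\nu,h)=\langle\delta,\mathcal Ah\rangle$. The next lemma shows that, when we differentiate $\mathcal Ah$ three times, the terms in which a derivative falls on $W$ are small.

**Lemma 2.5.** *Suppose that $\nu,\tilde\nu\in\mathcal K$, $W\in\mathcal W_\lambda$ and $W(1,1)=1$. If $h$ satisfies (2.12), then $I_h=O(Q)$ and*
$$
(\mathcal Ah)'''(x)=\int W\,\partial_x^3I_h\,\bar\nu(dy)+O(\lambda\omega(x)).
\tag{2.13}
$$
*Furthermore, Lemma 2.4 applies to $\varphi=\mathcal Ah$.*

*Proof.* Let $H(x)=xh(x)$. Then $I_h=H(x+y)-H(x)-H(y)$, and $H^{(j)}(x)=O(x^{4-j}\omega(x))$ for $j\le3$. Note that $x^3\omega(x)$ is increasing.

If $y\le x$, then
$$
\partial_x^iI_h=O\bigl(yx^{3-i}\omega(x)\bigr),\qquad i=0,1,2 .
$$
If $y>x$, then
$$
I_h=O\bigl(xy^3\omega(y)\bigr),\qquad\partial_xI_h=O\bigl(y^3\omega(y)\bigr),\qquad\partial_x^2I_h=O\bigl(y^2\omega(y)+x^2\omega(x)\bigr).
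$$
In particular $I_h=O(Q)$. By (2.1), (2.10) and the Leibniz rule,
$$
\partial_x^3(WI_h)-W\partial_x^3I_h=O(\lambda)\,b(x)b(y)\Bigl((x\wedge y)\omega(x)+\mathbf 1_{y>x}\,x^{-2}y^3\omega(y)\Bigr).
$$
Integrate this against $\bar\nu(dy)$. The first term contributes $O(\lambda\omega(x))$ by (2.11). In the second term $b(y)\le b(x)$ and $\int y^3\omega\,d\bar\nu=O(1)$, so it contributes $O(\lambda x^{-2}b(x)^2)=O(\lambda\omega(x))$. This proves (2.13).

For the last claim, write $g=h'''$ and note that
$$
\partial_x^3I_h=(x+y)g(x+y)-xg(x)+3\int_x^{x+y}g(u)\,du .
\tag{2.14}
$$
The measure $\bar\nu$ is finite, is supported away from $0$, and has all moments finite. With constants depending on $\bar\nu$, the integral in (2.13) is therefore $O(b(x)x^{-4/3})$ near $0$ and has polynomial growth at infinity. Similarly $\mathcal Ah(x)=O(xb(x))\to0$ as $x\to0$. ∎

Taking $h=x$ and $h=x^2$, for which (2.14) vanishes, we obtain
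$$
\Gamma_W(\nu,x^j)-\Gamma_W(\tilde\nu,x^j)=O(\lambda\|\nu-\tilde\nu\|),\qquad j=1,2 .
\tag{2.15}
$$

**Lemma 2.6 (Contraction).** *Let $(\nu_\tau,W_\tau)$ and $(\tilde\nu_\tau,\tilde W_\tau)$ be flows with weights in $\mathcal W_\lambda$, and suppose that $\nu_\tau,\tilde\nu_\tau\in\mathcal K$ throughout an interval. Put*
$$
d(\tau):=\|\nu_\tau-\tilde\nu_\tau\|,\qquad D(\tau):=\iint|W_\tau-\tilde W_\tau|\,Q\,d\tilde\nu_\tau\,d\tilde\nu_\tau .
$$
*Then $d$ is Lipschitz on this interval, and*
$$
d'\le-\tfrac15d+O(D)\quad\text{a.e.},\qquad|\xi-\tilde\xi|+|\eta-\tilde\eta|=O(\lambda d+D).
\tag{2.16}
$$

*Proof.* The second estimate follows from (2.8) and (2.15).

Let $h\in\mathcal H$, and subtract the two equations (2.7). Since $\langle\tilde\nu,h\rangle$ and $\langle\tilde\nu,xh'\rangle$ are $O(1)$, we get
$$
\frac d{d\tau}\langle\delta,h\rangle=\langle\delta,\mathcal Ah\rangle+(\eta-\xi)\langle\delta,h\rangle-\eta\langle\delta,xh'\rangle+O(\lambda d+D).
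\tag{2.17}
$$
By (2.7) and Lemma 2.3, the left side is $O(1)$, uniformly over $h\in\mathcal H$. So $d$ is Lipschitz.

Fix a time at which $d$ is differentiable, and choose $h\in\mathcal H$ with $g=h'''=\omega\operatorname{sign}\Delta$ at that time. The function $\tau\mapsto\langle\delta_\tau,h\rangle$ touches $d$ from below there. Hence $d'$ equals the right side of (2.17).

We first treat the rescaling terms. For $u>0$, Lemma 2.4 gives
$$
\langle\delta,h(u\,\cdot)\rangle\le\int u^3\omega(uz)|\Delta(z)|\,dz,
$$
with equality at $u=1$. The two sides therefore have the same derivative at $u=1$, so $\langle\delta,xh'\rangle=\int(3\omega+z\omega')|\Delta|\,dz$. Using $\xi=1+O(\lambda)$ and $\eta=2+O(\lambda)$, we find
$$
(\eta-\xi)\langle\delta,h\rangle-\eta\langle\delta,xh'\rangle=-\int\bigl(5M+\tfrac13z^{-7/3}\bigr)|\Delta|\,dz+O(\lambda d).
\tag{2.18}
$$

For the coagulation term, we use the sign of the term $-xg(x)$ in (2.14). Wherever $\Delta(x)\ne0$,
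$$
\operatorname{sign}\Delta(x)\,\partial_x^3I_h\le(x+y)\omega(x+y)-x\omega(x)+3\int_x^{x+y}\omega(u)\,du\le4My+3x^{-7/3}(x\wedge y).
$$
We have $\int y\,d\bar\nu=1$ and $\int(x\wedge y)\,\bar\nu(dy)\le\min\{1,Ax^{1/3}\}$. Considering $x\le(36A)^{-3}$ and $x>(36A)^{-3}$ separately shows that
$$
3x^{-7/3}\min\{1,Ax^{1/3}\}\le\tfrac1{12}x^{-7/3}+\tfrac12M .
$$
By (2.10), (2.11) and Lemma 2.5, it follows that
$$
\langle\delta,\mathcal Ah\rangle\le\int\bigl(\tfrac92M+\tfrac1{12}x^{-7/3}\bigr)|\Delta|\,dx+O(\lambda d).
\tag{2.19}
$$
Combining (2.17)–(2.19) gives $d'\le-d/4+O(\lambda d+D)$. This proves the lemma for small $\lambda$. ∎

### 2.3 Comparison with the Erdős–Rényi flow

The results of this subsection do not assume (2.5).

**Lemma 2.7.** *For every solution with weights in $\mathcal W_\lambda$, the flow is defined for all $\tau\ge0$ and remains in $\mathcal K$. It satisfies $\|\nu_\tau-\nu^0_\tau\|=O(\lambda)$ and $\kappa\ge e^\tau$. Moreover, $\sup_\tau m_p(\nu_\tau)<\infty$ for every integer $p\ge1$.*

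*Proof.* Apply Lemma 2.6 with $\tilde\nu=\nu^0$ and $\tilde W=1$, up to the first exit of $\nu_\tau$ from $\mathcal K$. We have $d(0)=0$. Also $D=O(\lambda)$, by Lemma 2.3 and the boundedness of $m_4(\nu^0_\tau)$. Hence $d=O(\lambda)$.

By Lemma 2.4, the values of $m_{2/3}+m_3$ for the two flows differ by at most $d$. For small $\lambda$ this is less than $1/2$, so by continuity there is no exit. Thus $\xi\le2$ and $\eta\ge1$ throughout. Since $\chi\to\infty$, it follows that $\tau\to\infty$ as $t\uparrow t_c$. It also follows that $\kappa\ge e^\tau$.

For $p\ge4$ we use induction. We have
$$
I_{x^p}=\sum_{j=1}^p\binom{p+1}jx^jy^{p+1-j}.
$$
By (2.10) and the induction hypothesis, the terms with $2\le j\le p-1$ make a bounded contribution to $\Gamma_W(\nu,x^p)$. The other two contribute at most $(p+1)(1+O(\lambda))(m_p+1)$. So (2.7) gives
$$
m_p'\le\bigl(2-p+O(p\lambda)\bigr)m_p+C_p\le-m_p+C_p
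$$
for some constant $C_p$, and $m_p$ is bounded. ∎

Call $h$ a *smooth step* if it is smooth, non-decreasing, zero near $0$ and constant near infinity. For such $h$, put
$$
\Phi_\tau(z):=\Gamma_{W_\tau}\bigl(\nu_\tau,h(\cdot/z)\bigr)\ge0 .
$$
By (2.4) and (2.6), for each fixed real $k>0$,
$$
\frac d{d\tau}\mathbb Eh(X_t/k)=\frac\chi\kappa\,\Phi_\tau(k/\kappa).
\tag{2.20}
$$

**Lemma 2.8.** *For every solution with weights in $\mathcal W_\lambda$ we have $\Phi_\tau(z)=O(\min\{z^{-0.4},z^{-3}\})$, with a constant depending on $h$. Furthermore, $\mathbb P(X_t\ge k)=O(k^{-0.4})$, uniformly in $t<t_c$.*

*Proof.* For any function $f$ we have
$$
I_f=x\bigl(f(x+y)-f(x)\bigr)+y\bigl(f(x+y)-f(y)\bigr).
$$
Hence there is a $c=c(h)>0$ such that, for $y\le x$,
$$
I_{h(\cdot/z)}(x,y)=O\bigl((y\wedge z)\mathbf 1_{x\ge cz}\bigr)=O\bigl(z^{-0.4}(xy)^{0.7}\bigr).
\tag{2.21}
$$
The second bound and (2.11) give $\Phi_\tau(z)=O(z^{-0.4})$. The first bound is $O(yx^3z^{-3})$, and so gives $\Phi_\tau(z)=O(z^{-3})$.

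Now take $h=0$ on $(0,1]$ and $h=1$ on $[2,\infty)$. Lemma 2.3 gives $\chi/\kappa\le\kappa^{-0.45}$ for small $\lambda$. For $k\ge1$, integrating (2.20) yields
$$
\mathbb P(X_t\ge2k)=O(k^{-0.4})\int_0^\infty\kappa^{-0.05}\,d\tau=O(k^{-0.4}).\qquad∎
$$

### 2.4 Convergence: proof of Theorem 2.2

Assume (2.5). Implicit constants may now depend on the solution, except in the terms $O(\lambda^2)$, where they depend only on $s$.

*Convergence of the flow.* By (2.5) and homogeneity,
$$
|W_\tau-s^{-\lambda}|=O\bigl(\kappa^{-\lambda}(s^{-\lambda}+s^{-2\lambda})\bigr)=O\bigl(e^{-\lambda\tau}b(x)b(y)\bigr).
\tag{2.22}
$$
Here we used $s\ge x\wedge y$ and $\lambda\le1/60$.

Apply Lemma 2.6 to the flow and its shift by $u\ge0$. We have $d(0)=O(1)$ and $D=O(e^{-\lambda\tau})$, uniformly in $u$. Thus
$$
\|\nu_{\tau+u}-\nu_\tau\|=O(e^{-\lambda\tau}).
$$
By Lemma 2.4, $\langle\nu_\tau,h\rangle$ converges for every smooth $h$ with compact support in $(0,\infty)$. So $\nu_\tau$ has a vague limit $\nu_*$. The moment bounds in Lemma 2.7 give $m_p(\nu_\tau)\to m_p(\nu_*)$ for all integers $p\ge1$. In particular $\nu_*\ne0$.

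By (2.16), there are constants $\xi_*$ and $\eta_*$ such that $\xi-\xi_*$ and $\eta-\eta_*$ are $O(e^{-\lambda\tau})$. These errors are integrable, so $\chi e^{-\xi_*\tau}$ and $\kappa e^{-\eta_*\tau}$ have limits in $(0,\infty)$. Define
$$
a:=1-\xi_*/\eta_* .
$$

If we compare two solutions satisfying (2.5), then $D\to0$ by (2.22). Hence $\nu_*$, $\xi_*$ and $\eta_*$ depend only on $s$ and $\lambda$. For two parameters $\lambda<\lambda'$, both flows have weights in $\mathcal W_{\lambda'}$, and
$$
|s^{-\lambda}-s^{-\lambda'}|\le C\,\frac{\lambda'-\lambda}\lambda\,b(x)b(y)
$$
for an absolute constant $C$. So Lemma 2.6 also shows that $a$ is continuous in $\lambda$.

*The expansion of $a$.* By (2.15) and Lemma 2.7,
$$
\Gamma_{W_\tau}(\nu_\tau,x^j)=\Gamma_{W_\tau}(\nu_\tau^0,x^j)+O(\lambda^2),\qquad j=1,2 .
$$
Let $\tau\to\infty$, using (2.9), (2.22) and the moment bounds for $\nu^0_\tau$. We obtain
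$$
\xi_*=\mathbb E\,s(Y,Y')^{-\lambda}+O(\lambda^2),\qquad\xi_*+\eta_*=\tfrac32\,\mathbb E\bigl[(Y+Y')\,s(Y,Y')^{-\lambda}\bigr]+O(\lambda^2),
$$
where $Y$ and $Y'$ are independent with density $(2\pi y)^{-1/2}e^{-y/2}$.

The sum $Z=Y+Y'$ is exponential with mean $2$, and is independent of $Y/Z$. By homogeneity, the ratio of the second expectation to the first is
$$
\mathbb EZ^{1-\lambda}/\mathbb EZ^{-\lambda}=2(1-\lambda).
$$
Hence $\eta_*/\xi_*=2-3\lambda+O(\lambda^2)$, and so $a=\frac12-\frac34\lambda+O(\lambda^2)$.

*Parts 1 and 2.* By (2.5) and (2.6), $dt/d\tau$ is asymptotic to a positive constant times $e^{-(\xi_*-\lambda\eta_*)\tau}=e^{-\sigma\eta_*\tau}$. Thus $t_c<\infty$. Writing $\varepsilon=t_c-t$, we see that each of
$$
\kappa\,\varepsilon^{1/\sigma},\qquad\chi\kappa^{a-1},\qquad(\kappa/\chi)\,\varepsilon^\beta
$$
has a limit in $(0,\infty)$. Part 1 now follows from $\nu_\tau\to\nu_*$. Part 2 follows from $\mathbb EX_t^p=\chi\kappa^{p-1}m_p(\nu_\tau)$.

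*Part 3.* Lemma 2.8 shows that $\rho(t_c)$ is a probability distribution. Let $h$ be a non-zero smooth step. Integrate (2.20) and substitute $z=k/\kappa$. For all large real $k$ this gives
$$
k^a\,\mathbb Eh(X_{t_c}/k)=\int_0^k\frac{\chi\kappa^{a-1}}\eta\,z^{a-1}\Phi_\tau(z)\,dz,
$$
where $\tau=\tau(k,z)$ is determined by $\kappa=k/z$.

For fixed $z$, we have $\tau\to\infty$ as $k\to\infty$. Then $\Phi_\tau(z)\to\Gamma_{s^{-\lambda}}(\nu_*,h(\cdot/z))$, by vague convergence and (2.22). The required uniform integrability follows from the first bound in (2.21) and $\nu_\tau\in\mathcal K$. Since $a>0.4$, Lemma 2.8 allows us to use dominated convergence in $z$. So $k^a\,\mathbb Eh(X_{t_c}/k)$ has a finite limit, which is positive because $\nu_*\ne0$.

It follows that the measures $k^a\,\mathbb P(X_{t_c}/k\in\cdot\,)$ converge vaguely on $(0,\infty]$ to a non-zero measure $\pi$. Replacing $k$ by $uk$ shows that $\langle\pi,h(\cdot/u)\rangle=u^{-a}\langle\pi,h\rangle$. Hence $\pi[u,\infty]=Bu^{-a}$ for some $B>0$. Since $\pi$ has no atom at $1$, part 3 follows. ∎

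## 3 Applications

### 3.1 Smoluchowski's equation

Let $K(x,y)=xy\,s(x,y)^{-\lambda}$, and consider
$$
c_k'=\sum_{i+j=k}K(i,j)c_ic_j-2c_k\sum_{j\ge1}K(k,j)c_j,\qquad c_k(0)=\mathbf 1_{k=1}.
\tag{3.1}
$$
This is Smoluchowski's equation, with time running at twice the usual speed.

On the positive integers we have $1\le K\le xy$. By Norris [17, Theorem 2.1], there is a unique solution on a maximal interval $[0,t_c)$ on which $\sum k^2c_k$ is finite, and it conserves mass there. If $t_c<\infty$, then $\sum k^2c_k\to\infty$ as $t\uparrow t_c$. The same holds if $t_c=\infty$, since the derivative of $\sum k^2c_k$ is at least $2$. Higher moments are locally bounded on $[0,t_c)$, by induction and Gronwall's inequality.

Thus $\rho_k=kc_k$ is a solution in the sense of Definition 2.1, with $w_t=s^{-\lambda}$. Condition (2.5) is immediate, and we obtain the following.

**Theorem 3.1 (Dynamical scaling).** *For every score $s$ and all sufficiently small $\lambda>0$, the conclusions of Theorem 2.2 hold for the solution of (3.1), with $\rho_k=kc_k$.* ∎

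Since $a=\frac12-\frac34\lambda+O(\lambda^2)$, we may assume, after decreasing $\lambda_0$, that
$$
a<(1-\lambda)/2 .
\tag{3.2}
$$
So the classical prediction [8] fails for all these kernels. Note that (3.2) is equivalent to $\beta<1$.

### 3.2 Achlioptas processes up to the critical time

We use [19, Theorem 1], which applies to randomized size rules; see [19, Section 2]. It gives a time $t_c\in(0,1]$, called $t_b$ there, and probability distributions $(\rho_k(t))_{k\ge1}$ with the following properties.

- For each $t\le t_c$ and $k\ge 1$, we have $N_k(tn)/n\to\rho_k(t)$ in probability.
- On compact subintervals of $[0,t_c)$ the convergence is uniform in $t$. There both $\rho_k(t)$ and, whp, $N_k(tn)/n$ have uniform exponential tails. In particular $L_1(tn)=O(\log n)$ whp, and all moments converge.
- We have $\sum_kk\rho_k(t)\to\infty$ as $t\uparrow t_c$.

**Theorem 3.2 (Component sizes).** *For every score $s$, all sufficiently small $\lambda>0$ and every $r\ge2$, the conclusions of Theorem 2.2 hold for the limiting component size distribution $\rho(t)$ of the $(s,\lambda)$-process. In particular, the susceptibility satisfies $\sum_kk\rho_k(t_c-\varepsilon)\sim B_1\varepsilon^{-\gamma}$.*

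*Proof.* Let $S_1,\dots,S_{r-1}$ be the scores of $r-1$ pairs of sizes, where all sizes are independent with distribution $\rho(t)$. Put $T=(\sum_iS_i^{-\lambda})^{-1}$, so that $1/(r-1)\le T\le S_1^\lambda$. The selected pair has sizes $(x,y)$ with probability $w_t(x,y)\rho_x\rho_y$, where
$$
w_t(x,y)=r\,\mathbb E\,\frac T{T+s(x,y)^\lambda}.
\tag{3.3}
$$

For fixed $k$, the conditional expected change in $N_k$ in one step is the right side of (2.3), evaluated at the empirical distribution $(N_j/n)_{j\ge1}$, up to an error $O(1/n)$. This expression is continuous in total variation. So the Azuma–Hoeffding inequality shows that $\rho$ satisfies (2.3) on $[0,t_c)$. By (2.2), we have $w_t\in\mathcal W_\lambda$.

It remains to check (2.5). A score is at most the larger of its arguments, so Lemma 2.8 shows that $\mathbb ET^2$ is bounded on $[0,t_c)$. Put $\theta(t)=r\,\mathbb ET$. This is positive, non-decreasing and bounded, and
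$$
0\le\theta(t)s^{-\lambda}-w_t\le r\,\mathbb E[T^2]\,s^{-2\lambda}.
$$
Finally, $T\ge1/(r-1)$ gives
$$
w_t(x,y)\ge s(x,y)^{-\lambda}\qquad\text{for }x,y\ge1 .
\tag{3.4}
$$
Hence Theorem 2.2 applies. ∎

## 4 The giant component

In this section we deduce the order of the giant component from the tail at time $t_c$. Constants may depend on $s$, $\lambda$ and $r$.

**Theorem 4.1 (Giant component).** *For every score $s$, all sufficiently small $\lambda>0$ and every $r\ge2$, there are $c,C,\varepsilon_0>0$ such that, for each fixed $0<\varepsilon\le\varepsilon_0$, the $(s,\lambda)$-process whp satisfies*
$$
c\,\varepsilon^\beta n\le L_1\bigl((t_c+\varepsilon)n\bigr)\le C\,\varepsilon^\beta n .
$$

The upper bound holds because components much smaller than $\varepsilon^{-1/\sigma}$ change little in time $\varepsilon$. For the lower bound, we show that much larger components soon join the giant. This second step is a version of the gelation argument of Jeon [13] and of Escobedo, Mischler and Perthame [9].

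*Proof.* Each $N_k$ changes by at most $2k$ per step. So the processes $(N_k(tn)/n)_{k\ge1}$, for $0\le t\le2$, are tight, and their limits are continuous. Pass to a subsequence converging in distribution, and use Skorokhod's theorem to make the convergence almost sure. The limit $\rho(t)$ may be random after time $t_c$.

Put $\rho_\infty=1-\sum_k\rho_k$, and let $X_t$ take the value $\infty$ with probability $\rho_\infty(t)$. Write $F_k(t)=\mathbb P(X_t\ge k)$. Both $F_k$ and $\rho_\infty$ are non-decreasing in $t$.

By [18, Theorem 2], for every $\zeta>0$ there is a $K$ such that whp $\sum_{k\ge K}N_k<L_1+\zeta n$ at all steps. Hence $L_1(tn)/n\to\rho_\infty(t)$ in probability along the subsequence. It therefore suffices to show that every such limit almost surely satisfies $\rho_\infty(t_c+\varepsilon)=\Theta(\varepsilon^\beta)$, with deterministic constants.

We use the quantities $\sum_xh(x)N_x/n$, for $h=x\wedge j$ and for $h=1\wedge(j/x)$. For fixed $j$ they change by $O(1/n)$ per step, so their martingale parts vanish in the limit. Their drifts are given by (2.4) and (3.3) for the empirical distribution, except that pairs inside one component contribute nothing. We bound these drifts by continuous functions of finitely many coordinates, so the bounds pass to the limit.

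*Upper bound.* Let $U_j(t)=\mathbb E(X_t\wedge j)$. By Theorem 3.2 there is a $C_1$ such that $U_j(t_c)\le C_1j^{1-a}$ for all $j$. Fix $k$, and consider times $t\ge t_c$ for as long as
$$
U_j(t)\le2C_1j^{1-a}\qquad\text{for all }j\le k .
\tag{4.1}
$$
At such times $F_j=O(j^{-a})$ for $j\le k$. Since $T\le S_1^\lambda$, for $x,y\le k$ we have
$$
w_t(x,y)\le2rF_k+2r\,s(x,y)^{-\lambda}\,\mathbb E[X_t^\lambda;\,X_t<k]=O\bigl(s(x,y)^{-\lambda}\bigr).
$$
The last step uses $s(x,y)\le k$ and $\lambda<a$.

Let $j\le k$ and $h=x\wedge j$. Then $I_h\le2(x\wedge j)(y\wedge j)$. Also $w_t(x,y)\le w_t(x\wedge j,y\wedge j)$, and $s(x,y)\ge xy/j$ for $x,y\le j$. Hence
$$
U_j'=O\Bigl(j^\lambda\bigl(\mathbb E(X_t\wedge j)^{1-\lambda}\bigr)^2\Bigr)=O\bigl(j^{\lambda+2(1-\lambda-a)}\bigr)=O\bigl(j^{1-a}k^\sigma\bigr).
$$
By continuity, (4.1) persists until time $t_c+\varepsilon$ if $k=\lfloor c_1\varepsilon^{-1/\sigma}\rfloor$ for a small constant $c_1>0$. With this value of $k$,
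$$
\rho_\infty(t_c+\varepsilon)\le F_k(t_c+\varepsilon)=O(k^{-a})=O(\varepsilon^\beta).
\tag{4.2}
$$

*Lower bound.* Keep the same $k$, and let $j\ge k$. For $h=1\wedge(j/x)$ we have $I_h\le0$ everywhere, and $I_h=-j$ when $x,y\ge j$. Put $q_j(t)=\mathbb P(j\le X_t<2j)$. By (3.4) and (4.2),
$$
j(2j)^{-\lambda}\int_{t_c}^{t_c+\varepsilon}q_j^2\,dt\le\mathbb Eh(X_{t_c})-\mathbb Eh(X_{t_c+\varepsilon})\le F_j(t_c+\varepsilon)=O(\varepsilon^\beta).
\tag{4.3}
$$

Let $L\ge1$ be an integer. For $t_c\le t\le t_c+\varepsilon$,
$$
F_{Lk}(t_c)-\rho_\infty(t_c+\varepsilon)\le F_{Lk}(t)-\rho_\infty(t)=\sum_{i\ge0}q_{2^iLk}(t).
$$
Average over $t$, and apply the Cauchy–Schwarz inequality and (4.3) to each term. Since $(1-\lambda)/\sigma=1+\beta$, this gives
$$
F_{Lk}(t_c)-\rho_\infty(t_c+\varepsilon)\le C_2\,\varepsilon^{(\beta-1)/2}(Lk)^{-(1-\lambda)/2}\le C_3\,L^{-(1-\lambda)/2}\varepsilon^\beta .
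$$
On the other hand, Theorem 3.2 gives $F_{Lk}(t_c)\ge c_2L^{-a}\varepsilon^\beta$. None of these constants depends on $L$. By (3.2), we may fix $L$ so large that $C_3L^{-(1-\lambda)/2}\le c_2L^{-a}/2$. Then
$$
\rho_\infty(t_c+\varepsilon)\ge\tfrac12c_2L^{-a}\varepsilon^\beta,
$$
which completes the proof. ∎
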